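\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}}
\def\one{{\mathbf 1}}
\def\ep{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
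\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\pagestyle{plain}

\title{The Hilbert problem for simple vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cV$ be a simple, strongly finitely generated vertex superalgebra whose weights are bounded below. We show that $\cV^G$ is strongly finitely generated for every reductive group $G$ of grading-preserving automorphisms. This proves a conjecture of Lian and Linshaw, which was known for free field algebras, for certain generic deformations of them, and for finite groups. For an arbitrary closed subgroup $H\subset G$, we show that $\cV^H$ is strongly finitely generated if and only if $\CC[G]^H$ is finitely generated. Finally, the lower bound on the weights cannot be removed: we construct a simple, strongly finitely generated conformal vertex algebra with a $\CC^*$-orbifold that is not strongly finitely generated.
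\end{abstract}

\maketitle

\section{Introduction}

One of the main ways to produce new vertex algebras is to pass from a vertex algebra $\cV$ to the {\it orbifold} $\cV^G$ of vectors fixed by a group $G$ of automorphisms. Orbifolds are usually described by listing {\it strong generators}, that is, fields whose derivatives and normally ordered products span the algebra. By analogy with Hilbert's finiteness theorem in invariant theory, Creutzig and Linshaw \cite{CLI} formulated the following {\it Hilbert problem}: does strong finite generation pass from a simple vertex algebra $\cV$ to $\cV^G$ whenever $G$ is reductive? Some hypothesis like simplicity is needed, since the answer is negative for commutative vertex algebras, even when $G=\ZZ/2\ZZ$ \cite{DA,LL}. Lian and Linshaw conjectured a positive answer for simple vertex operator algebras that are $\mathbb N$-graded with finite-dimensional weight spaces; see the introduction of \cite{LL}.

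In \cite{CLI} the problem was solved for the symplectic fermion algebra $\cA(n)$. The proof first shows that $\cA(n)^{Sp(2n)}$ is of type $\cW(2,4,\dots,2n)$, by computing quantum corrections to the classical relations, and then treats every other orbifold as an extension of this one. The other free field algebras are handled in the same way \cite{LI,LII,LIV}, and a deformation argument gives the result for affine vertex algebras and $\cW$-algebras at generic level \cite{LIII,CLII,CLIII}. For general $\cV$, the known results concern finite groups. Miyamoto \cite{M} showed that $C_2$-cofiniteness passes to cyclic orbifolds. Recently, Riesen \cite{R} solved the Hilbert problem for all finite $G$, when $\cV$ is a simple, purely even, $\mathbb N$-graded vertex algebra with one-dimensional weight zero space.

The purpose of this paper is to settle the problem for all reductive groups. The following is Theorem \ref{main}.

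\begin{mainthm}
Let $\cV$ be a strongly finitely generated graded vertex superalgebra whose weights are bounded below, and let $G$ be a reductive group of grading-preserving automorphisms. Assume that either
\begin{enumerate}
\item $\cV$ is simple, or
\item $\cV$ is connected and $G$ acts faithfully on its simple quotient.
\end{enumerate}
Then $\cV^G$ is strongly finitely generated.
\end{mainthm}

Case (1) contains the conjecture of Lian and Linshaw. No conformal vector is required, the weight spaces may be infinite-dimensional, and negative weights are allowed.

The proof has two steps. The first goes back to \cite{LI,CLI}: by Weyl's polarization theorem, $\cV^G$ is strongly generated by invariants of bounded length in the generators of $\cV$. The second step bounds the number of derivatives in these invariants. Here the closest earlier work is \cite{R}. Riesen considers products of fields with their poles cleared, shows that they satisfy differential equations when an invariant subset of the fields is translated, and obtains enough equations by inserting auxiliary fields. We use the same framework. His auxiliary fields are indexed by the elements of $G$, and he concludes that invariants of bounded length and large weight vanish in Zhu's commutative algebra $R_{\cV^G}$. That conclusion is false for infinite groups. For the $A_1$ lattice vertex algebra and $G=\CC^*$, the image of $e^{\alpha}_{(-n)}e^{-\alpha}$ in $R_{\cV^G}=\CC[\alpha]$ is a nonzero multiple of $\alpha^{n+1}$.

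We therefore bound the weights of {\it derivations} of $R_{\cV^G}$. There are two new ingredients. One is an exact formula for the leading term of a correlation function as an invariant subset of the fields moves to infinity (Lemma \ref{cluster}). The other is Cramer's rule, applied to a generator of $\cV$ together with an auxiliary Wronskian (Theorem \ref{bound}). Simplicity is used only to ensure that this Wronskian generates the unit ideal. The resulting bound on the weights of the generators is explicit, but it is far from sharp, and we do not obtain minimal generating sets.

\subsection{Consequences}
If $\cV$ is connected, the multiplicity space in $\cV$ of every irreducible $G$-module is $C_1$-cofinite over $\cV^G$ (Theorem \ref{modules}). For a closed subgroup $H\subset G$, the orbifold $\cV^H$ is strongly finitely generated exactly when $\CC[G]^H$ is finitely generated (Theorem \ref{nonred}). Taking $G=Sp(2n)$ extends the theorem of \cite{CLI} to a criterion for every closed group of automorphisms of $\cA(n)$, and shows that some orbifolds of $\cA(32)$ are not finitely generated at all. Reductive orbifolds of the simple algebras $L_k(\fg)$ and $\cW_k(\fg,f)$ are strongly finitely generated at every level. For the universal algebra $V^k(\fg)$ and $\dim G>0$, the generic result of \cite{LIII} holds precisely when $k\neq0$ (Theorem \ref{affine}).

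\subsection{The grading hypothesis}
The question in \cite{CLI} does not mention a grading, and in that generality the answer is negative. In Section \ref{sec:counter} we give a counterexample with $G=\CC^*$, in which $\cV$ is simple and is $\ZZ$-graded by a $G$-invariant conformal vector. The only hypothesis of case (1) that it violates is the lower bound on the weights. We do not know whether there is such an example with $G$ finite.

\section{Vertex algebras}

We work over $\CC$, and {\it vertex algebra} will mean vertex superalgebra; see \cite{K,LeL} for the basic theory. We write $Y(a,z)=\sum_n a_{(n)}z^{-n-1}$, and denote the vacuum by $\one$, the translation operator by $T$, and the parity of $a$ by $|a|$. Recall the identities
\begin{align}
[a_{(m)},b_{(n)}]&=\sum_{j\geq0}\binom mj (a_{(j)}b)_{(m+n-j)},\label{comm}\\
(a_{(m)}b)_{(n)}&=\sum_{j\geq0}(-1)^j\binom mj\Big(a_{(m-j)}b_{(n+j)}-(-1)^{m+|a||b|}\,b_{(m+n-j)}a_{(j)}\Big).\label{iter}
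\end{align}
An {\it ideal} is a $\ZZ/2\ZZ$-graded subspace stable under $T$ and all modes. A subspace $U$ {\it strongly generates} $\cV$ if $\cV$ is spanned by the vectors
\begin{equation}\label{mono}
\mu_m(a^1\otimes\cdots\otimes a^k)=a^1_{(-1-m_1)}\cdots a^k_{(-1-m_k)}\one,\qquad k\geq0,\quad m_i\geq0,
\end{equation}
with $a^i\in U$. We extend $\mu_m$ linearly to tensors and put $|m|=\sum_i m_i$.

A {\it grading} is a decomposition $\cV=\bigoplus_{\Delta\in\mathbb R}\cV[\Delta]$, compatible with parity, such that $\wt\one=0$ and $\wt(a_{(n)}b)=\wt a+\wt b-n-1$. A vector or subspace is {\it homogeneous} if it has a single weight and a single parity. We call $\cV$ {\it connected} if $\cV[0]=\CC\one$ and there are no negative weights. Then $\cV$ has a unique maximal graded ideal $\cI$, and $\cV/\cI$ is simple. Indeed, any nonzero vector of $\cV/\cI$ is sent to $\one$ by a homogeneous operator that sends its top weight component to $\one$.

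Reductive groups are complex algebraic groups, possibly disconnected. They act rationally, by automorphisms preserving weight and parity. The $G$-equivariant projection $\rho:\cV\to\cV^G$ commutes with $T$ and with the modes of elements of $\cV^G$.

\subsection{Li's filtration}
For $n\geq2$, let $C_n(\cV)$ be the span of all $a_{(-n)}b$. These spaces decrease with $n$, and $R_\cV=\cV/C_2(\cV)$ is a supercommutative algebra under $a_{(-1)}b$. Strong generators of $\cV$ generate $R_\cV$. Let $F^p\cV$ be the span of the vectors \eqref{mono} with $a^i\in\cV$ and $|m|\geq p$. By \cite{Li}, $\gr\cV=\bigoplus_pF^p\cV/F^{p+1}\cV$ is a supercommutative algebra under $a_{(-1)}b$. It has a derivation induced by $T$, and it is generated as a differential algebra by $F^0\cV/F^1\cV=R_\cV$. The next lemma is also due to Li \cite{Li}; we repeat the argument because our gradings are more general.

\begin{lemma}\label{sep}
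Suppose that the weights of $\cV$ are bounded below. For each $\Delta$ we have $F^p\cV\cap\cV[\Delta]=0$ for large $p$. Consequently, a graded subspace whose image generates $R_\cV$ strongly generates $\cV$.
\end{lemma}

\begin{proof}
Write $C_n=C_n(\cV)$. By \eqref{comm}, $C_n$ is stable under negative modes, and negative modes supercommute with $b_{(-n)}$ up to operators with image in $C_{n+1}$. Applying \eqref{iter} to $(a_{(-1)}b)_{(1-2n)}$ gives $a_{(-n)}b_{(-n)}\cV\subset C_{n+1}$ for $n\geq2$.

We claim that a product of negative modes, at least $2^{n-2}$ of which have index $\leq-2$, maps $\cV$ into $C_n$. This is clear for $n=2$. If $X$ and $X'$ are two such products for $n$, then $X'\cV\subset C_n$, and
$$Xb_{(-n)}v\equiv\pm b_{(-n)}Xv\equiv0\pmod{C_{n+1}}.$$
So $XX'\cV\subset C_{n+1}$, and the claim follows by induction.

If $|m|\geq n2^n$ in \eqref{mono}, then either some $m_i\geq n$, or at least $2^n$ of the $m_i$ are nonzero. Hence $F^{n2^n}\cV\subset C_n$. If all weights are at least $-h$, those of $C_n$ are at least $n-1-2h$. This proves the first statement. The second follows by descending induction on $p$ in each weight space.
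\end{proof}

\subsection{Wronskians}
The following is a version of a lemma of Dong and Mason \cite{DM}.

\begin{lemma}\label{inj}
Let $\cL$ be a simple vertex algebra of countable dimension, and let $A_1,\dots,A_k$ be subspaces, each of a single parity. Then the linear map on $A_1\otimes\cdots\otimes A_k$ given by $a^1\otimes\cdots\otimes a^k\mapsto Y(a^1,z_1)\cdots Y(a^k,z_k)\one$ is injective.
\end{lemma}

\begin{proof}
By induction, it suffices to show that the map $A_1\otimes\cL\to\cL((z))$, $a\otimes b\mapsto Y(a,z)b$, has zero kernel. Suppose that $\sum_iY(a^i,z)b^i=0$. This relation persists when the parity operator or $T$ is applied to all the $b^i$, the latter because $Y(a,z)T=(T-\partial_z)Y(a,z)$. For any $c$, locality gives $(z-w)^M\sum_iY(a^i,z)Y(c,w)b^i=0$ for some $M$. Since $z-w$ acts injectively on $\cL((z))((w))$, the relation also persists when a mode of $c$ is applied to all the $b^i$.

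Now $\cL$ is irreducible under these operators and has countable dimension, so their commutant is $\CC$. The kernel therefore has the form $A'\otimes\cL$. Since $Y(a,z)\one\neq0$ for $a\neq0$, we get $A'=0$.
\end{proof}

Let $E$ be an irreducible $G$-module with basis $e_1,\dots,e_d$. The tensor
$$\alpha_E=\sum_{\sigma\in S_d}\sgn(\sigma)\,e_{\sigma(1)}\otimes\cdots\otimes e_{\sigma(d)}$$
transforms by the character $\det_E$. If $\iota:E\to\cV$ is an equivariant embedding with homogeneous image, we define its {\it Wronskian} by
$$\Omega_\iota(x_1,\dots,x_d)=\sum_{\sigma\in S_d}\sgn(\sigma)\,Y(\iota e_{\sigma(1)},x_1)\cdots Y(\iota e_{\sigma(d)},x_d)\one.$$
We call the action of $G$ on $\cV$ {\it nondegenerate} if every irreducible $G$-module has such an embedding for which the coefficients of $\Omega_\iota$ generate $\cV$ as an ideal.

Suppose that the coefficients of $\Omega_\iota$ do generate $\cV$. For any $\omega$, the span of all $b_{(n)}\omega$ is stable under all modes \cite[Proposition 4.5.6]{LeL}. So modulo $T\cV$, the vacuum is a finite sum of vectors $b_{(n)}\omega$, with $b$ homogeneous and $\omega$ a coefficient of $\Omega_\iota$. Applying $\rho$ replaces each $b$ by its component of type $\det_E^{-1}$. We obtain
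\begin{equation}\label{unit}
\one\in\sum_{l=1}^r b^l_{(n_l)}\omega^l+T(\cV^G),
\end{equation}
where the $\omega^l$ are coefficients of $\Omega_\iota$, and the $b^l$ are homogeneous and transform by $\det_E^{-1}$.

\begin{lemma}\label{nondeg}
Under the hypotheses of the Main Theorem, the action of $G$ is nondegenerate.
\end{lemma}

\begin{proof}
Let $\cL=\cV$ in case (1) and $\cL=\cV/\cI$ in case (2). Then $\cL$ is simple and $G$ acts faithfully on it. We first show that every irreducible $G$-module occurs in $\cL$, as in \cite{DLM}.

If $E$ occurs, it has an embedding with homogeneous image. The Wronskian of this embedding is nonzero by Lemma \ref{inj}, so its coefficients generate $\cL$. By \eqref{unit}, $\det_E^{-1}$ occurs. Lemma \ref{inj} also shows that the constituents of a tensor product of modules that occur again occur. In particular $E^*\subset E^{\otimes(d-1)}\otimes\det_E^{-1}$ occurs. A finite-dimensional $G$-stable space of generators of $\cL$ is a faithful $G$-module, and every irreducible $G$-module is a constituent of a tensor product of copies of this module and its dual. Hence they all occur, and case (1) is proved.

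In case (2), lift the embedding of $E$ from $\cL$ to $\cV$, using complete reducibility. The Wronskian of the lift has a homogeneous coefficient outside $\cI$. This coefficient generates a graded ideal not contained in $\cI$, which must be $\cV$.
\end{proof}

\section{Invariants of bounded length}\label{sec:length}

In this section and the next, $\cV$ is strongly finitely generated with weights bounded below, and $G$ is a reductive group acting on $\cV$. Fix a finite-dimensional graded $G$-submodule $U$ that strongly generates $\cV$, and a decomposition of $U$ into homogeneous irreducible summands. The results of this section adapt the argument of \cite[Section 6]{CLI}.

\begin{lemma}\label{weyl}
There is an integer $D\geq1$ such that for $k>D$, the space $(U^{\otimes k})^G$ is spanned by permutations of tensors $t\otimes s$, where $t$ and $s$ are invariant tensors of positive length.
\end{lemma}

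\begin{proof}
Ignore the parity on $U$. By Weyl's theorem \cite[Theorem 2.5.A]{We}, the algebras $\Sym(U\otimes\CC^k)^G$ are generated by polarizations of generators of the one with $k=\dim U$. That algebra is finitely generated by Hilbert's theorem. So all of them are generated in degree at most some $D$ independent of $k$. The component of multidegree $(1,\dots,1)$ is $(U^{\otimes k})^G$. For $k>D$ it is spanned by products of two multihomogeneous invariants of positive degree, and the supports of their multidegrees partition $\{1,\dots,k\}$.
\end{proof}

We may take $t$ and $s$ to lie in tensor products of the summands of $U$. Let $\cE\subset\cV^G$ be the span of all $\mu_m(t)$ with $t\in(U^{\otimes k})^G$ and $1\leq k\leq D$. It is a graded subspace. Since $\wt\mu_m(t)=\wt t+|m|$, its part $\cE_{\leq\Delta}$ of weight at most $\Delta$ is finite-dimensional for each $\Delta$.

\begin{lemma}\label{length}
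$\cE$ strongly generates $\cV^G$.
\end{lemma}

\begin{proof}
The algebra $\gr\cV$ is generated by the classes of $T^jU$, $j\geq0$. Hence any $v\in\cV^G\cap F^p\cV$ of weight $\Delta$ is congruent modulo $F^{p+1}\cV$ to a sum of vectors $\mu_m(t)$ of weight $\Delta$, where $|m|=p$ and the $t$ are tensors on $U$. Applying $\rho$, we may assume that each $t$ is invariant. By Lemma \ref{weyl} and the supercommutativity of $\gr\cV$, the vector $v$ is then congruent to a linear combination of normally ordered products of elements of $\cE$. The difference lies in $\cV^G\cap F^{p+1}\cV$, so we can repeat the argument. The process terminates by Lemma \ref{sep}.
\end{proof}

\section{A degree bound for correlation functions}

Let $X\subset\cV$ be a finite-dimensional graded $G$-submodule. Choose an even integer $N\geq0$ such that $(z-w)^N[Y(a,z),Y(b,w)]=0$ for all $a,b\in X$. For $t=a^1\otimes\cdots\otimes a^k\in X^{\otimes k}$, define
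$$Y_t(z)=\prod_{i<j}(z_i-z_j)^N\,Y(a^1,z_1)\cdots Y(a^k,z_k),\qquad P_t(z)=Y_t(z)\one,$$
and extend linearly in $t$. By locality, permuting the pairs $(a^i,z_i)$ changes $P_t$ only by the usual sign. Since $P_t$ has no negative powers of the last variable, it lies in $\cV[[z_1,\dots,z_k]]$.

If $t$ is invariant, the coefficients of $P_t$ lie in $\cV^G$. If $t$ is homogeneous, the coefficient of a monomial of degree $r$ has weight
\begin{equation}\label{wt}
\wt t+r-N\tbinom k2.
\end{equation}
Finally, $e^{yT}P_t(z)=P_t(z+y)$, where $z+y=(z_1+y,\dots,z_k+y)$.

The next lemma is a form of associativity, which also appears in \cite[Section 3]{R}.

\begin{lemma}\label{assoc}
For homogeneous $t\in X^{\otimes p}$ and $s\in X^{\otimes q}$, we have
$$P_{t\otimes s}(x+y,z)=\prod_{i=1}^p\prod_{j=1}^q(y+x_i-z_j)^N\;Y\big(P_t(x),y\big)P_s(z)$$
in $\cV((y))[[x,z]]$.
\end{lemma}

\begin{proof}
Let $\eta=(-1)^{|t||s|}$. Moving the fields of $s$ to the left gives
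$$P_{t\otimes s}(x+y,z)=\eta\prod_{i,j}(y+x_i-z_j)^N\;Y_s(z)e^{yT}P_t(x).$$
If $u$ is a coefficient of $P_t$, then $e^{yT}u=Y(u,y)\one$. So for large $M$, locality gives
$$\prod_j(y-z_j)^M\Big(\eta\,Y_s(z)e^{yT}u-Y(u,y)P_s(z)\Big)=0.$$
The coefficient of a given monomial in $x$ involves only finitely many $u$. The corresponding coefficients of the two sides of the lemma therefore agree after multiplication by a power of $\prod_j(y-z_j)$. Both lie in $\cV((y))[[z]]$, where this multiplication is injective.
\end{proof}

\subsection{Tangent pairs}
Put $R=R_{\cV^G}$. A {\it tangent pair of weight $\Delta$} consists of a unital algebra homomorphism $\ep:R\to\CC$ that vanishes in all nonzero weights, and a linear functional $\varphi:R\to\CC$ that vanishes in all weights other than $\Delta$, such that
$$\varphi(uv)=\ep(u)\varphi(v)+\varphi(u)\ep(v).$$
We regard $\ep$ and $\varphi$ as functionals on $\cV$ through the map $\cV\xrightarrow{\rho}\cV^G\to R$. For $u\in\cV^G$ and $v\in\cV$ we have $\rho(u_{(n)}v)=u_{(n)}\rho(v)$, which lies in $C_2(\cV^G)$ when $n\leq-2$. Hence
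\begin{equation}\label{decay}
\varphi\big(Y(u,y)v\big)\in\ep(u)\varphi(v)+\varphi(u)\ep(v)+y^{-1}\CC[y^{-1}].
\end{equation}

Define $\ep_t(z)=\ep(P_t(z))$ and $\varphi_t(z)=\varphi(P_t(z))$. For homogeneous $t\in X^{\otimes k}$, \eqref{wt} shows that each of these is zero or a homogeneous {\it polynomial}, of degree
\begin{equation}\label{degs}
\deg\ep_t=N\tbinom k2-\wt t,\qquad \deg\varphi_t=\Delta+N\tbinom k2-\wt t.
\end{equation}

The first equation below is the analogue of the partial translation equations of \cite{R}. The second identifies the leading term.

\begin{lemma}\label{cluster}
Let $t\in(X^{\otimes p})^G$ and $s\in X^{\otimes q}$ be homogeneous. Put $K=Npq$ and $\nabla=\partial_{x_1}+\cdots+\partial_{x_p}$. Then
$$\nabla^{K+1}\varphi_{t\otimes s}(x,z)=0,\qquad \nabla^K\varphi_{t\otimes s}(x,z)=K!\,\big(\ep_t(x)\varphi_s(z)+\varphi_t(x)\ep_s(z)\big).$$
\end{lemma}

\begin{proof}
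Apply $\varphi$ to Lemma \ref{assoc}. The coefficients of $P_t$ are invariant, so \eqref{decay} applies. The prefactor is monic of degree $K$ in $y$. Hence the polynomial $\varphi_{t\otimes s}(x+y,z)$ has degree at most $K$ in $y$, and its coefficient of $y^K$ is $\ep_t\varphi_s+\varphi_t\ep_s$. Now differentiate in $y$ and set $y=0$.
\end{proof}

\begin{thm}\label{bound}
Suppose that the action of $G$ is nondegenerate. For each $k\geq1$ there is a number $\Delta_k$ such that every tangent pair $(\ep,\varphi)$ of weight $\Delta>\Delta_k$ satisfies $\varphi(\mu_m(s))=0$ for all $s\in U^{\otimes k}$ and all $m$.
\end{thm}

\begin{proof}
We first make some choices that do not depend on the tangent pair. For each summand $E$ of $U$, choose an embedding $\iota:E\to\cV$ and vectors $b^1,\dots,b^r$ satisfying \eqref{unit}. Let $X$ be spanned by $U$ together with all these spaces $\iota(E)$ and vectors $b^l$, and choose $N$ for this $X$. Let $d_0$ be the largest dimension of a summand of $U$, and let $h$ bound the absolute values of the weights of $U$. Fix an integer $\delta>N\binom k2+kh$. By \eqref{degs}, $\ep_s$ has degree less than $\delta$ for all $s\in U^{\otimes k}$.

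Now fix $(\ep,\varphi)$. Let $s=e\otimes s'$, where $e$ lies in a summand $E$ of dimension $d$, and $s'\in U^{\otimes(k-1)}$ is a product of homogeneous vectors. We will bound the degree of $\varphi_s$ in its first variable.

Since $\ep(\one)=1$ and $\ep$ vanishes on $T(\cV^G)$, \eqref{unit} shows that $\ep\big(Y(b,w)\Omega_\iota(x_1,\dots,x_d)\big)\neq0$ for some $b$ among the $b^l$. The tensor
$$t=b\otimes\iota^{\otimes d}(\alpha_E)\in X^{\otimes(d+1)}$$
is homogeneous and invariant. Multiplication by a nonzero polynomial is injective on iterated Laurent series, so
\begin{equation}\label{nonzero}
\ep_t(w,x_1,\dots,x_d)\neq0.
\end{equation}

Number the factors of $E^{\otimes(d+1)}$ by $0,\dots,d$. Let $c_j$ be the tensor with $e$ in position $j$ and $\alpha_E$ in the remaining positions, in order. Then $\sum_j(-1)^jc_j$ is alternating, so it vanishes because $\bigwedge^{d+1}E=0$. This is Cramer's rule. Map $E^{\otimes(d+1)}$ to $X^{\otimes(d+1)}$ by the inclusion $E\subset U$ in position $0$ and by $\iota$ in the other positions, and let $\tilde c_j$ be the image of $c_j$. The polynomials
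$$f_j=\varphi_{b\otimes\tilde c_j\otimes s'}(w,x_0,x_1,\dots,x_d,z),\qquad z=(z_1,\dots,z_{k-1}),$$
then satisfy
\begin{equation}\label{cramer}
f_0-f_1+\cdots+(-1)^df_d=0.
\end{equation}

In $b\otimes\tilde c_j\otimes s'$, the $d+1$ positions with variables $w$ and $x_i$ ($i\neq j$) carry an invariant tensor, since $b$ transforms by $\det_E^{-1}$. Each position has a fixed parity, so moving these positions to the front changes $f_j$ only by an overall sign. Put
$$K=N(d+1)k,\qquad \nabla_j=\partial_w+\sum_{i\neq j}\partial_{x_i}\qquad(0\leq j\leq d).$$
Lemma \ref{cluster} gives $\nabla_j^{K+1}f_j=0$ for all $j$, and
$$\nabla_0^Kf_0=\pm K!\,\big(\ep_t(w,x_1,\dots,x_d)\,\varphi_s(x_0,z)+\varphi_t(w,x_1,\dots,x_d)\,\ep_s(x_0,z)\big).$$
Apply the operator $\partial_{x_0}^\delta\nabla_0^K\prod_{j=1}^d\nabla_j^{K+1}$ to \eqref{cramer}. It kills $f_1,\dots,f_d$. Since $\partial_{x_0}^\delta\ep_s=0$, we are left with
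\begin{equation}\label{key}
\prod_{j=1}^d\nabla_j^{K+1}\Big(\ep_t(w,x_1,\dots,x_d)\;\partial_{x_0}^\delta\varphi_s(x_0,z)\Big)=0.
\end{equation}
For $j\geq1$, the operator $\nabla_j-\partial_{x_0}$ involves only the variables $w,x_1,\dots,x_d$, and lowers the total degree in them by one. The component of \eqref{key} of degree $\deg\ep_t$ in these variables is therefore
$$\ep_t\cdot\partial_{x_0}^{\,\delta+d(K+1)}\varphi_s=0.$$
By \eqref{nonzero}, $\varphi_s$ has degree less than $\delta+d(K+1)$ in its first variable.

This holds for every product $s$ of vectors from the summands of $U$. By the symmetry of $P_s$, the polynomial $\varphi_s$ has degree less than $\delta+d_0(N(d_0+1)k+1)$ in each of its $k$ variables. On the other hand, if $\varphi_s\neq0$, its total degree is at least $\Delta-kh$ by \eqref{degs}. Thus $\varphi_s=0$ for all $s\in U^{\otimes k}$ as soon as $\Delta$ exceeds
\begin{equation}\label{explicit}
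\Delta_k=k\big(h+\delta+d_0(N(d_0+1)k+1)\big).
\end{equation}
Cancelling the factor $\prod_{i<j}(z_i-z_j)^N$ in $\CC((z_1))\cdots((z_k))$, we get $\varphi(Y(a^1,z_1)\cdots Y(a^k,z_k)\one)=0$ for all $a^i\in U$. The numbers $\varphi(\mu_m(a^1\otimes\cdots\otimes a^k))$ are coefficients of this series.
\end{proof}

\section{The Hilbert problem}

\begin{thm}\label{general}
Let $\cV$ be strongly finitely generated with weights bounded below, and let $G$ be a reductive group acting nondegenerately on $\cV$. Then $\cV^G$ is strongly generated by the finite-dimensional space $\cE_{\leq\Delta_*}$, where $\Delta_*=\max(\Delta_1,\dots,\Delta_D)$.
\end{thm}

\begin{proof}
By Lemma \ref{length}, the image of $\cE$ generates $R=R_{\cV^G}$. By Theorem \ref{bound}, a tangent pair of weight greater than $\Delta_*$ has $\varphi(\cE)=0$, and hence $\varphi=0$. Let $R'\subset R$ be the subalgebra generated by the image of $\cE_{\leq\Delta_*}$. By Lemma \ref{sep}, it suffices to prove that $R'=R$. (When $\cV$ is connected this is immediate, since we have shown that $R_{>0}/R_{>0}^2$ vanishes in weights above $\Delta_*$.)

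Choose a homogeneous basis of $\cE$. Let $A\subset R'$ be the finitely generated commutative algebra generated by the images of the even basis vectors of weight zero. Call the images of the other basis vectors {\it letters}.

For each $\Delta$, only finitely many monomials of weight $\Delta$ in the letters are nonzero. To see this, let $-h_0$ be a lower bound for the weights of $\cV$. In a nonzero monomial, the product of the letters of negative weight is nonzero, so it has weight at least $-h_0$. The letters of positive weight then have total weight at most $\Delta+h_0$. As $\cE_{\leq\Delta+h_0}$ and $\cE_{\leq0}$ are finite-dimensional, there are finitely many possibilities for both products. The letters of weight zero are odd and finite in number, so each occurs at most once. In particular, $R[\Delta]$ is a finitely generated $A$-module.

Let $\fp$ be a maximal ideal of $A$. Put $\bar R=R/\fp R$, let $\bar R'$ be the image of $R'$, and let $\fm\subset\bar R$ be the ideal generated by the letters. Then $\bar R=\CC1+\fm$, and by the previous paragraph
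\begin{equation}\label{nil}
\fm^r\cap\bar R[\Delta]=0\qquad\text{for }r\text{ large, depending on }\Delta.
\end{equation}
We claim that $\bar R'=\bar R$. We may assume $\bar R\neq0$. Then $1\notin\fm$ by \eqref{nil}, so $\bar R=\CC1\oplus\fm$. The projection onto $\CC$, together with any functional on $(\fm/\fm^2)[\Delta]$, defines a tangent pair of weight $\Delta$. So every letter of weight greater than $\Delta_*$ lies in $\fm^2$. It follows that $\bar R=\bar R'+\fm^r$ for all $r$, and \eqref{nil} proves the claim.

Thus the finitely generated $A$-module $Q=R[\Delta]/R'[\Delta]$ satisfies $Q=\fp Q$ for every maximal ideal $\fp$. By Nakayama's lemma, $Q=0$.
\end{proof}

Combining this with Lemma \ref{nondeg}, we obtain the Main Theorem.

\begin{thm}\label{main}
Let $\cV$ be a strongly finitely generated vertex superalgebra with weights bounded below, and let $G$ be a reductive group of grading-preserving automorphisms. If $\cV$ is simple, or if $\cV$ is connected and $G$ acts faithfully on its simple quotient, then $\cV^G$ is strongly finitely generated.
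\end{thm}

\begin{cor}\label{tensor}
Let $\cV$ and $G$ be as in Theorem \ref{main}. Let $\cB$ be any strongly finitely generated vertex algebra with weights bounded below on which $G$ acts. Then $(\cV\otimes\cB)^G$ is strongly finitely generated.
\end{cor}

\begin{proof}
The Wronskians in $\cV$ also generate the unit ideal of $\cV\otimes\cB$, so Theorem \ref{general} applies.
\end{proof}

\begin{thm}\label{modules}
Let $\cV$ and $G$ be as in Theorem \ref{main}, let $E$ be a finite-dimensional $G$-module, and let $M=(\cV\otimes E^*)^G$. Then $M/(\cV^G)_{(-2)}M$ is a finitely generated $R_{\cV^G}$-module. If $\cV$ is connected, $M$ is $C_1$-cofinite; that is, the span of the vectors $u_{(-1)}v$, with $u\in\cV^G$ of positive weight and $v\in M$, has finite codimension in $M$.
\end{thm}

\begin{proof}
Let $\cB=\Sym(E^*\otimes\CC[T])$ be the free commutative vertex algebra on $E^*$, placed in weight one. The polynomial degree in $\cB$ gives a decomposition $\cW=(\cV\otimes\cB)^G=\bigoplus_{i\geq0}\cW^i$, with $\cW^0=\cV^G$ and $\cW^1=M\otimes\CC[T]$. By Corollary \ref{tensor}, $R_\cW$ is finitely generated. Its degree one part is therefore a finitely generated module over its degree zero part $R_{\cV^G}$.

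The operator $T$ acts on $M/(\cV^G)_{(-2)}M$ and commutes there with $u_{(-1)}$ for $u\in\cV^G$. The surjection
$$\cW^1\to M/(\cV^G)_{(-2)}M,\qquad v\otimes T^j\mapsto(-T)^jv,$$
commutes with these operators $u_{(-1)}$, and kills $T\cW^1$ and $\cW^0_{(-2)}\cW^1$. By skew-symmetry it also kills $\cW^1_{(-2)}\cW^0$. So it factors through the degree one part of $R_\cW$, which proves the first statement. The second follows by dividing by the positive weight part of $R_{\cV^G}$.
\end{proof}

\subsection{Non-reductive groups}
For a closed subgroup $H\subset G$, the algebra $\CC[G]^H$ is a $G$-module under left translation. For every rational $G$-module $Z$, evaluation at the identity gives an isomorphism
\begin{equation}\label{transfer}
(Z\otimes\CC[G]^H)^G\cong Z^H.
\end{equation}
This is the classical transfer principle; see \cite{G}.

\begin{thm}\label{nonred}
Let $\cV$ and $G$ be as in Theorem \ref{main}, and let $H\subset G$ be a closed subgroup. The following are equivalent.
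\begin{enumerate}
\item $\cV^H$ is strongly finitely generated.
\item $\cV^H$ is finitely generated as a vertex algebra.
\item $\CC[G]^H$ is a finitely generated algebra.
\end{enumerate}
\end{thm}

\begin{proof}
Regard $A=\CC[G]^H$ as a commutative vertex algebra of weight zero, with $T=0$. Then \eqref{transfer} is an isomorphism of vertex algebras $(\cV\otimes A)^G\cong\cV^H$. So (3) implies (1) by Corollary \ref{tensor}, and (1) clearly implies (2).

Assume (2). A finite generating set lies in $(\cV\otimes A')^G$ for some finitely generated $G$-stable subalgebra $A'\subset A$. Since $(\cV\otimes A')^G$ is a vertex subalgebra, it equals $(\cV\otimes A)^G$, and hence $(\cV\otimes(A/A'))^G=0$. Every irreducible $G$-module occurs in $\cV$ by Lemma \ref{nondeg}, so $A'=A$.
\end{proof}

\begin{cor}
For a closed subgroup $H\subset Sp(2n)$, the orbifold $\cA(n)^H$ is strongly finitely generated if and only if $\CC[Sp(2n)]^H$ is finitely generated. There is a closed subgroup $H\subset Sp(64)$ such that $\cA(32)^H$ is not finitely generated.
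\end{cor}

\begin{proof}
The first statement holds because $\cA(n)$ is simple. Nagata \cite{N} found a closed subgroup $H\subset GL(32)$ such that $\CC[\CC^{32}]^H$ is not finitely generated. Embed $GL(32)$ in $Sp(64)$ through its action on $\CC^{64}=\CC^{32}\oplus(\CC^{32})^*$. If $\CC[Sp(64)]^H$ were finitely generated, then by \eqref{transfer} and Hilbert's theorem the same would be true of $\CC[\CC^{64}]^H$, and of its quotient $\CC[\CC^{32}]^H$.
\end{proof}

\subsection{Affine vertex algebras and Heisenberg cosets}
Case (1) of the Main Theorem applies to $L_k(\fg)$ and $\cW_k(\fg,f)$ at all levels. For the universal affine vertex algebra, case (2) gives a sharp result.

\begin{thm}\label{affine}
Let $\fg$ be a simple Lie algebra and $G\subset\operatorname{Aut}(\fg)$ a reductive subgroup. Then $V^k(\fg)^G$ is strongly finitely generated for every $k\neq0$. If $\dim G>0$, then $V^0(\fg)^G$ is not strongly finitely generated.
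\end{thm}

\begin{proof}
For $k\neq0$ the pairing $a_{(1)}b$ on $\fg$ is nondegenerate. So $\fg$ injects into $L_k(\fg)$, and Theorem \ref{main} applies.

Let $k=0$ and $\dim G>0$. Choose a nonzero $x\in\operatorname{Lie}(G)\subset\fg$ such that $\operatorname{ad}x$ is diagonalizable with integer eigenvalues. Let $\cW\subset V^0(\fg)$ be the kernel of $x_{(0)}$, which contains $V^0(\fg)^G$. Let $J$ be the span of $T\cW$ and of all $u_{(-1)}v$ with $u,v\in\cW$ of positive weight. If $V^0(\fg)^G$ were strongly finitely generated, all its elements of large weight would lie in $J$.

By \eqref{comm}, $\theta=x_{(1)}$ is a derivation of all products on $\cW$. It kills $\fg$ because $k=0$, so it preserves $J$. Let $\{a^i\}$ and $\{a_i\}$ be dual bases of $\fg$ for the Killing form, with $[x,a^i]=\lambda_ia^i$. Then
$$u_n=\sum_ia^i_{(-n-1)}a_i\in V^0(\fg)^G,\qquad \theta^nu_n=\sum_i\lambda_i^n\,a^i_{(-1)}a_i.$$
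The weight two space of $V^0(\fg)$ modulo $T\fg$ is $\Sym^2\fg$, and the image of $J$ there is $\Sym^2(\fg^x)$, where $\fg^x$ is the centralizer of $x$. For even $n>0$, the element $\sum_i\lambda_i^na^ia_i$ is not in $\Sym^2(\fg^x)$. So $u_n\notin J$ for all even $n>0$.
\end{proof}

\begin{cor}
Let $\cV$ be simple and strongly finitely generated, with weights bounded below. Let $\fh\subset\cV[1]$ be a finite-dimensional even subspace that generates a nondegenerate Heisenberg algebra $\cH$, and whose zero modes act semisimply. Then the coset $\cC=\operatorname{Com}(\cH,\cV)$ is strongly finitely generated.
\end{cor}

\begin{proof}
The joint eigenvalues of the zero modes generate a finitely generated subgroup $\Gamma\subset\fh^*$. The torus $G=\operatorname{Hom}(\Gamma,\CC^*)$ acts on $\cV$, and $\cV^G=\cH\otimes\cC$ by the representation theory of the Heisenberg algebra. Thus $R_\cC$ is a quotient of $R_{\cV^G}$, and the result follows from Theorem \ref{main} and Lemma \ref{sep}.
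\end{proof}

By case (2), the same proof applies to the coset of the Cartan subalgebra in $V^k(\fg)$ for $k\neq0$. For $\fg=\mathfrak{sl}_2$, explicit generators at all nonzero levels are given in \cite{AW}.

\section{A counterexample with weights unbounded below}\label{sec:counter}

\begin{thm}\label{counter}
There is a simple, strongly finitely generated vertex algebra $\cV$, which is $\ZZ$-graded by a conformal vector, and an action of $G=\CC^*$ fixing the conformal vector, such that $\cV^G$ is not strongly finitely generated.
\end{thm}

We will take $\cV=\cB\otimes\cM$, with $G$ acting only on $\cB$.

Let $\cM$ be the vacuum module of $\cW_{1+\infty}$ with central charge $c\notin\ZZ$. It is a simple, connected conformal vertex algebra, freely generated by fields $J^l$ of weight $l+1$, for $l\geq0$. The modes $J^l_{(m)}=-t^m\partial_t^l$ span, together with the center, a central extension of the Lie algebra of differential operators on $\CC^*$ \cite{KR,FKRW}. In particular, $R_\cM=\CC[J^0,J^1,\dots]$ is not finitely generated. For $m\geq1$ we compute
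$$[J^2_{(1)},J^l_{(-m)}]=(2m+l)\,J^{l+1}_{(-m)}-m(m+1)\,J^l_{(-m-1)}.$$
By induction on $l$, it follows that $\cM$ is obtained from $\one$ by applying $J^2_{(1)}$ and the operators $J^0_{(-m)}$, $m\geq1$. Each of these operators strictly raises the weight.

Let $\cB$ be the $\beta\gamma$-system with $\gamma$ and $T\gamma$ inverted; compare the localizations in \cite{MSV}. Explicitly, put
$$\cO=\CC[\gamma_0^{\pm1},\gamma_1^{\pm1},\gamma_2,\gamma_3,\dots],\qquad\cB=\cO[\beta_0,\beta_1,\dots],$$
with $T\gamma_j=\gamma_{j+1}$ and $T\beta_j=\beta_{j+1}$, and define
$$\beta(z)=\sum_{j\geq0}\Big(\beta_j\frac{z^j}{j!}+\frac{j!}{z^{j+1}}\frac{\partial}{\partial\gamma_j}\Big),\qquad\gamma(z)=\sum_{j\geq0}\Big(\gamma_j\frac{z^j}{j!}-\frac{j!}{z^{j+1}}\frac{\partial}{\partial\beta_j}\Big).$$
For $f\in\cO$, let $Y(f,z)=f(\gamma(z),\gamma'(z),\dots)$, expanded in powers of the polar parts. This is a field, because the regular parts of $\gamma(z)$ and $\gamma'(z)$ are invertible in $\cO[[z]]$, and the polar parts act locally nilpotently. These fields commute with each other and are local with $\beta(z)$, so the existence theorem \cite{K} makes $\cB$ a vertex algebra.

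The algebra $\cB$ is strongly generated by $\beta_0,\gamma_0,\gamma_0^{-1},\gamma_1^{-1}$. It contains $\cO$ as a commutative subalgebra, with $Y(f,z)g=(e^{zT}f)g$. The conformal vector $\beta_{(-1)}T\gamma$ gives $\wt\gamma_j=j$ and $\wt\beta_j=j+1$, so $\gamma_1^{-1}$ has weight $-1$. Let $\zeta\in G$ act by $\gamma_j\mapsto\zeta\gamma_j$ and $\beta_j\mapsto\zeta^{-1}\beta_j$. This action fixes the conformal vector.

\begin{lemma}\label{cexgen}
$\cV=\cB\otimes\cM$ is simple and strongly finitely generated.
\end{lemma}

\begin{proof}
An ideal is stable under multiplication by the $\gamma_j$ and under differentiation in the $\beta_j$ and $\gamma_j$. If it is nonzero, it therefore contains some $\one\otimes v\neq0$, and then it contains the vacuum because $\cM$ is simple.

Let $S$ be the span of the vectors \eqref{mono} formed from the four strong generators of $\cB$, the vector $\one\otimes J^0$, and the vectors $\gamma_0^i\otimes J^2$ for $i=0,1,2$. Note that $\one\otimes v\in S$ implies $\cB\otimes v\subset S$. We show that $\one\otimes v\in S$ for all $v\in\cM[n]$, by induction on $n$. This is clear for $v=\one$ and for $v=J^0_{(-m)}v'$, so let $v=J^2_{(1)}v'$ with $v'\in\cM[n-1]$. By induction $\cB\otimes v'\subset S$, so $S$ contains
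\begin{align*}
\sum_{i=0}^2\binom2i(\gamma_0^i\otimes J^2)_{(-1)}\big((-\gamma_0)^{2-i}\gamma_1^{-2}\otimes v'\big)&=\Res_z\,z^{-1}\Big(\frac{e^{zT}\gamma_0-\gamma_0}{\gamma_1}\Big)^2\otimes Y(J^2,z)v'\\
&=\one\otimes v+\sum_{j\geq2}g_j\otimes J^2_{(j)}v'
\end{align*}
for some $g_j\in\cO$. For $j\geq2$, the vector $J^2_{(j)}v'$ has weight $n+1-j<n$. So the last sum lies in $S$ by induction, and $\one\otimes v\in S$.
\end{proof}

\begin{lemma}\label{cexR}
The algebra $\cC=\cB^G$ satisfies $R_\cC\neq0$.
\end{lemma}

\begin{proof}
We have $\cO^G=\CC[\lambda_0^{\pm1},\lambda_1,\lambda_2,\dots]$, where $\lambda_j=T^j(\gamma_1/\gamma_0)$. The invariant vector $a=\gamma_{(-1)}\beta$ generates a Heisenberg algebra, so its negative modes commute. Its nonnegative modes preserve $\cO^G$. Filter $\cB$ by the degree in the $\beta_j$. On the associated graded space, $j!\,a_{(-1-j)}$ acts as multiplication by $T^j(\gamma_0\beta_0)$, and these elements freely generate $\cO[\beta_0,\beta_1,\dots]$ over $\cO$ because $\gamma_0$ is invertible. Hence
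$$\cC\cong\CC[a_{(-1)},a_{(-2)},\dots]\otimes\cO^G.$$

Define a functional $\chi$ on $\cC$ as follows. It vanishes on $a_{(-l)}\cC$ for all $l\geq1$, and on $\cO^G$ it is the algebra homomorphism with $\lambda_0\mapsto1$ and $\lambda_j\mapsto0$ for $j\geq1$. Since $\chi(\one)=1$, it suffices to show that $\chi(u_{(-m)}v)=0$ for all $u,v\in\cC$ and $m\geq2$.

By \eqref{iter} and induction on the number of modes of $a$ in $u$, we may assume that $u\in\cO^G$. By \eqref{comm}, $[u_{(-m)},a_{(-l)}]$ is then a linear combination of modes $u'_{(-m')}$ with $u'\in\cO^G$ and $m'\geq2$. So by induction on the number of modes of $a$ in $v$, we may assume that $v\in\cO^G$ as well. In that case $\chi(u_{(-m)}v)=\chi(T^{m-1}u)\chi(v)/(m-1)!=0$, because $T\cO^G$ lies in the ideal generated by $\lambda_1,\lambda_2,\dots$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
By Lemma \ref{cexgen}, it remains to consider $\cV^G=\cC\otimes\cM$. Since
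$$C_2(\cC\otimes\cM)\subset C_2(\cC)\otimes\cM+\cC\otimes C_2(\cM),$$
the algebra $R_{\cV^G}$ surjects onto $R_\cC\otimes\CC[J^0,J^1,\dots]$. By Lemma \ref{cexR}, this algebra is not finitely generated. Hence $\cV^G$ is not strongly finitely generated.
\end{proof}

\begin{remark}
If no grading is required, there is a smaller example. Replace $\cB$ by the commutative vertex algebra $\CC[y^{\pm1}]$ with $Ty=y$, on which $G=\CC^*$ acts by scaling $y$. This algebra is simple, and the generation argument of Lemma \ref{cexgen} applies with $\gamma_0=\gamma_1=y$. The orbifold of $\CC[y^{\pm1}]\otimes\cM$ is then $\cM$ itself.
\end{remark}

\end{document}
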